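# On cyclic subgroups and the lifting of equivalences between blocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be an odd prime. We prove that a Morita equivalence, a derived equivalence or a stable equivalence of Morita type between two blocks in characteristic $p$ lifts to the Witt vectors if and only if it lifts on every cyclic subgroup of a defect group. The lift is then unique. Nothing is assumed about sources, defect groups or fusion systems. For $p=2$ the same holds for equivalences given modulo $4$. In particular, for odd $p$, a Morita equivalence lifts as soon as its restrictions to cyclic subgroups have twisted diagonal vertices. The underlying theorem on orders also gives, for odd $p$, a proof that endopermutation modules lift which does not use their classification.

*Keywords:* finite groups, blocks, Morita equivalences, derived equivalences, lifting, endopermutation modules

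## 1. Introduction

Throughout this paper $p$ is a prime, $\mathcal O$ is a complete discrete valuation ring of characteristic $0$ with maximal ideal $p\mathcal O$, and $k=\mathcal O/p\mathcal O$. The main example is the ring of Witt vectors of a perfect field. We put
$$q=p\ \text{ if } p \text{ is odd},\qquad q=4\ \text{ if } p=2 .$$
A bar denotes reduction modulo $q$, so $\bar{\mathcal O}=k$ when $p$ is odd. For a quotient ring $R$ of $\mathcal O$ and an $\mathcal O$-module $L$ we write $L_R=R\otimes_{\mathcal O}L$.

To compare the ordinary characters of two equivalent blocks, one lifts the equivalence to characteristic $0$ and applies Broué's construction of a perfect isometry [Bro90]. Huang's almost isotypies [Hua24] are built in this way. Lifting can fail. Indeed, there are non-isomorphic $2$-groups with isomorphic group algebras in characteristic $2$ [GMR22], and their group algebras over $\mathcal O$ are not isomorphic [RS87].

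The known general lifting theorems put a condition on the sources of the bimodules. Splendid equivalences lift, by Rickard [Ric96, Theorem 5.2]. Morita and stable equivalences with endopermutation source lift, by Kessar and Linckelmann [KL18, Theorem 1.13]; this depends on the classification of endopermutation modules [Bou06]. For various tame blocks, lifts have been determined by explicit calculation [HKL07, Eis12]. We give a necessary and sufficient condition that applies to all blocks and all sources.

**Notation 1.1.** We fix finite groups $G$ and $H$ and block algebras $A=\mathcal OGb$ and $B=\mathcal OHc$. We let $P$ be a defect group of $b$ and $p^e$ its exponent.

**Definition 1.2.** Let $R$ be $\mathcal O$ or a non-zero quotient of $\mathcal O$. An *equivalence over $R$* between $b$ and $c$ is an object of one of the following types. All bimodules are finitely generated projective on each side, and $X^*$ is the $R$-dual of $X$.

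- (M) An $(A_R,B_R)$-bimodule inducing a Morita equivalence.
- (S) An $(A_R,B_R)$-bimodule $X$ with $X\otimes_{B_R}X^*\cong A_R\oplus U$ and $X^*\otimes_{A_R}X\cong B_R\oplus U'$, where $U$ and $U'$ are projective bimodules.
- (D) A bounded complex of $(A_R,B_R)$-bimodules inducing a derived equivalence.

Complexes are considered up to isomorphism in the derived category.

Let $X$ be an equivalence over $\bar{\mathcal O}$. We say that $X$ *lifts* if it is the reduction of an equivalence of the same type over $\mathcal O$. For $C\le G$, we say that $X$ *lifts on $C$* if $\mathrm{Res}_{C\times H}(X)$ is the reduction of an $\mathcal O(C\times H)$-lattice, or, in type (D), of a bounded complex of such lattices.

Our main result is the following.

**Theorem 1.3.** *Let $X$ be an equivalence over $\bar{\mathcal O}$ between $b$ and $c$, of any of the three types. The following are equivalent.*

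(i) *$X$ lifts.*

(ii) *$X$ lifts on every cyclic subgroup of $P$.*

(iii) *$X$ is the reduction of an equivalence of the same type over $\mathcal O/qp^e\mathcal O$.*

*If these conditions hold, then the lift is unique up to isomorphism.*

The proof identifies the obstructions. There is one for each non-trivial $u\in P$. It is defined once $X$ lifts on $\langle u^p\rangle$, and it lies in the centre of $kC_G(u)\mathrm{br}_{\langle u\rangle}(b)$; see Proposition 4.3.

For odd $p$ we obtain a sufficient condition that refers to characteristic $p$ only.

**Theorem 1.4.** *Let $p$ be odd, and let $M$ be an equivalence of type* (M) *or* (S) *over $k$ between $b$ and $c$. Suppose that, for every cyclic subgroup $C$ of $P$, the vertices of the indecomposable summands of $\mathrm{Res}_{C\times H}(M)$ meet $1\times H$ trivially. Then $M$ lifts.*

In type (M), it follows that $b$ and $c$ are perfectly isometric and have the same decomposition matrix, provided that $k$ is large enough.

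Suppose that $k$ is algebraically closed and $M$ is indecomposable with endopermutation source. Then $M$ has twisted diagonal vertices [Lin18b, Theorem 9.11.2], so the hypothesis holds by Mackey's formula. Thus, for odd $p$, Theorem 1.4 contains the existence of lifts in [KL18, Theorem 1.13].

**Corollary 1.5.** *Let $p$ be odd and let $\alpha:A_k\to B_k$ be a $k$-algebra isomorphism. Suppose that, for each $u\in P$, the element $\alpha(ub)$ is conjugate in $B_k^\times$ to the image of an element of $H$.*

(i) *The map $\alpha$ lifts to an isomorphism $A\cong B$.*

(ii) *If $G$ and $H$ are $p$-groups, then $\alpha(G)$ is conjugate to $H$ in $(kH)^\times$. In particular $G\cong H$.*

These results come from a theorem on orders. An *$\mathcal O$-order* is an $\mathcal O$-algebra that is free of finite rank over $\mathcal O$. Let $\Lambda$ be one. We call a homomorphism $\sigma:G\to\bar\Lambda^\times$ *of permutation type* if, for each $p$-subgroup $Q$ of $G$, conjugation by $\sigma(Q)$ permutes some $\bar{\mathcal O}$-basis of $\bar\Lambda$. A *lift of $\sigma$ on $Q$* is a homomorphism $Q\to\Lambda^\times$ that reduces to $\sigma|_Q$.

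**Theorem 1.6.** *Let $\Lambda$ be an $\mathcal O$-order and let $\sigma:G\to\bar\Lambda^\times$ be of permutation type.*

(i) *The homomorphism $\sigma$ has a lift on $G$ if and only if it has a lift on every cyclic $p$-subgroup $C$ for which the Brauer quotient $\Lambda_k(C)$ is non-zero.*

(ii) *Any two lifts on $G$ are conjugate under $1+q\Lambda$, and each of them makes $\Lambda$ a $p$-permutation $\mathcal OG$-module.*

The case of a matrix algebra gives the following.

**Corollary 1.7.** *Let $p$ be odd and let $V$ be a $kG$-module such that $\mathrm{End}_k(V)$ is a $p$-permutation module. Then $V$ lifts to an $\mathcal OG$-lattice $\hat V$ such that $\mathrm{End}_{\mathcal O}(\hat V)$ is a $p$-permutation module.*

The statement of Corollary 1.7 is known, and only its proof is new. Alperin [Alp01] proved it directly for endotrivial modules. Bouc [Bou06, Corollary 8.5] deduced it for $p$-groups from the classification of endopermutation modules, and Lassueur and Thévenaz [LT18] extended it to finite groups.

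The uniqueness in Theorem 1.6 rests on a successive approximation argument modelled on Weiss [Wei88]. Lifting from a sufficiently high power of $p$, as in Theorem 1.3 (iii), goes back to Maranda [Mar53] and D. G. Higman [Hig59], whose bounds for group algebras depend on the order of the group. The new point is the existence statement in Theorem 1.6 (i).

The next proposition shows two limits of these results.

**Proposition 1.8.**

(i) *For $p=2$, Theorem 1.6* (i) *is false if $q=4$ is replaced by $2$.*

(ii) *Let $p$ be odd, $k\ne\mathbb F_p$ and $e\ge1$. Then the modulus $p^{e+1}$ in Theorem 1.3* (iii) *cannot be replaced by $p^e$.*

**Remark 1.9.** Theorem 1.3 concerns a given equivalence. It does not decide whether two blocks related by an equivalence that does not lift are related by another one that does. We also do not decide whether a Morita equivalence over $\mathcal O$ must preserve defect groups or give an almost isotypy, nor whether the hypothesis of Theorem 1.4 forces endopermutation sources.

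Section 2 collects standard facts. Section 3 treats the uniqueness of lifts for $p$-groups, and Section 4 their existence. Section 5 contains what we need about cyclic groups. Theorem 1.6 is proved in Section 6, Theorems 1.3 and 1.4 in Section 7, and Proposition 1.8 in Section 8.

## 2. Preliminaries

All modules are finitely generated.

**2.1. Permutation modules.** Let $S$ be a finite $p$-group. If an $\mathcal OS$-lattice $L$ has an $S$-stable basis, then the orbit sums form a basis of $L^S$. Hence $L^S/pL^S=(L_k)^S$. A direct summand of $L$ again has an $S$-stable basis.

Let $W$ be a $kS$-module with an $S$-stable basis $\mathcal X$. The Brauer quotient $W(S)$ has as a basis the images of the $S$-fixed elements of $\mathcal X$. The Brauer map $\mathrm{br}_S$ records the coefficients at these elements.

Let $Q$ be a maximal subgroup of $S$. The relative trace $\mathrm{Tr}_Q^S$ sends the $Q$-orbit sum of $y\in\mathcal X$ to its $S$-orbit sum if the stabiliser of $y$ lies in $Q$, and to $0$ otherwise. Consequently:

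> (2.1) An element $r\in W^S$ lies in $\mathrm{Tr}_Q^S(W^Q)$ if and only if it has coefficient $0$ at every $y\in\mathcal X$ whose stabiliser is not contained in $Q$.

**Lemma 2.2.** *Let $\Lambda$ be an $\mathcal O$-order, $r\in\Lambda$ and $n\ge0$. Then $1+qp^nr$ has a $p^n$-th root in $1+q\,\mathcal O[r]$.*

*Proof.* Take the binomial series $\sum_j\binom{1/p^n}{j}(qp^n)^jr^j$. For $j\ge 1$, the coefficient of $r^j$ has valuation at least $j\,v_p(q)-(j-1)/(p-1)$. This is at least $v_p(q)$ and tends to infinity with $j$. $\square$

**2.3. Tilting complexes.** Let $R$ be as in Definition 1.2. We use three known results.

(a) An equivalence $X$ of type (D) over $R$ restricts to a tilting complex of right $B_R$-modules. The left action identifies $A_R$ with its endomorphism algebra in the homotopy category [Ric91a].

(b) Conversely, a tilting complex $T$ of right $B$-modules together with an isomorphism $A\cong\mathrm{End}(T)$ comes from an equivalence of type (D) over $\mathcal O$ [Ric91a, Kel00].

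(c) Every tilting complex over $B_k$ is the reduction of a tilting complex over $B$ [Ric91b].

**Lemma 2.4.** *Let $T$ be a bounded complex of projective right $B$-modules such that $\mathrm{Hom}(T_k,T_k[i])=0$ in the homotopy category for all $i\ne0$. Let $\Lambda=\mathrm{End}(T)$, again in the homotopy category. Let $R\to R'$ be a surjection between non-zero quotients of $\mathcal O$, where $R=\mathcal O$ is allowed.*

(i) *$\Lambda$ is an $\mathcal O$-order, and $\Lambda_R=\mathrm{End}(T_R)$.*

(ii) *Let $Y$ be a bounded complex of $R$-free right $B_R$-modules. In the derived categories, every isomorphism $T_{R'}\cong R'\otimes_RY$ lifts to an isomorphism $T_R\cong Y$.*

*Proof.* A bounded complex of free $R$-modules is homotopy equivalent to one whose differential vanishes modulo $p$. So, if its reduction modulo $p$ has homology only in degree $0$, it is homotopy equivalent to a free module in degree $0$.

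Applying this to $\mathrm{Hom}^\bullet_B(T,T)$ gives (i). Applying it to $\mathrm{Hom}^\bullet_{B_R}(T_R,Y)$ shows that the isomorphism in (ii) lifts to a chain map. The cone of this map is acyclic modulo $p$, hence acyclic. $\square$

## 3. On the uniqueness of lifts

Throughout this section $S$ is a finite $p$-group and $\Lambda$ is an $\mathcal O$-order.

**Lemma 3.1.** *Let $\rho,\rho':S\to\Lambda^\times$ be homomorphisms that are congruent modulo $p^m$, where $q\mid p^m$. Suppose that conjugation by $\rho(S)$ permutes a basis of $\Lambda$. Then $\rho$ and $\rho'$ are conjugate under $1+p^m\Lambda$.*

*Proof.* We use induction on $|S|$. Let $Q$ be a maximal subgroup of $S$ and let $g\in S\setminus Q$. After conjugating $\rho'$, we may assume that $\rho'=\rho$ on $Q$.

Let $\Gamma=\Lambda^Q$ be the centraliser of $\rho(Q)$, and let $\gamma$ be conjugation by $\rho(g)$ on $\Gamma$. Then $\gamma^p=1$, and $\gamma$ permutes the basis of $Q$-orbit sums. Write $\Gamma=\Gamma_0\oplus\Gamma_1$, where $\Gamma_0$ is spanned by the fixed basis elements and $\Gamma_1$ by the orbits of length $p$. Put $N=1+\gamma+\dots+\gamma^{p-1}$.

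The elements $\rho(g)$ and $\rho'(g)$ induce the same automorphism of $\rho(Q)$. So $\rho'(g)=(1+p^na)\rho(g)$ with $a\in\Gamma$ and $n\ge m$. They also have the same $p$-th power, and therefore
$$(1+p^na)(1+p^n\gamma(a))\cdots(1+p^n\gamma^{p-1}(a))=1. \tag{3.1}$$
We show that conjugating $\rho'$ by an element of $1+p^n\Gamma$ makes $a$ divisible by $p$. Such a conjugation does not change $\rho'$ on $Q$, so the lemma follows by repeating the step and passing to the limit.

By (3.1), $N(a)\in p\Gamma$. Conjugating $\rho'$ by $1+p^ny$, with $y\in\Gamma$, replaces $a$ by $a+y-\gamma(y)$ modulo $p$. On $\Gamma_1/p\Gamma_1$, the kernel of $N$ is the image of $1-\gamma$. So we may assume that $a\in\Gamma_0+p\Gamma$. In particular $\gamma(a)\equiv a\pmod p$.

Since $3n\ge n+2$, equation (3.1) now gives
$$p^nN(a)+p^{2n}\sum_{0\le i<j<p}\gamma^i(a)\gamma^j(a)\equiv0\pmod{p^{n+2}} .$$
The second term is divisible by $p^{n+2}$. This is clear if $n\ge2$. If $n=1$, then $p$ is odd, and the sum is congruent to $\binom p2a^2\equiv0$ modulo $p$.

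Hence $N(a)\in p^2\Gamma$. The $\Gamma_0$-component of $N(a)$ is $p$ times that of $a$, so $a\in p\Gamma$. $\square$

For odd $p$ and $\mathcal O=\mathbb Z_p$, the next lemma is a consequence of [Wei88, Theorem 3].

**Lemma 3.2.** *Let $L$ be an $\mathcal OS$-lattice. Every $S$-stable basis of $\bar L$ lifts to an $S$-stable basis of $L$.*

*Proof.* Lift the basis arbitrarily to a basis $\mathcal X$ of $L$. Let $\rho:S\to\mathrm{End}_{\mathcal O}(L)^\times$ permute $\mathcal X$ in the way that $S$ permutes its reduction. Conjugation by $\rho(S)$ permutes the matrix units, and the given action is congruent to $\rho$ modulo $q$. By Lemma 3.1, the given action is $u\rho u^{-1}$ for some $u\equiv1\pmod q$. Then $u\mathcal X$ is the required basis. $\square$

**Proposition 3.3.** *Let $\sigma:S\to\bar\Lambda^\times$ be of permutation type. Every lift of $\sigma$ on $S$ makes $\Lambda$ a permutation $\mathcal OS$-module. Two lifts that are congruent modulo $p^m$, where $q\mid p^m$, are conjugate under $1+p^m\Lambda$.*

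*Proof.* Apply Lemma 3.2 to $\Lambda$, and then Lemma 3.1. $\square$

## 4. On extending a lift from a maximal subgroup

Throughout this section $S$ is a finite $p$-group, $\Lambda$ is an $\mathcal O$-order, and $\sigma:S\to\bar\Lambda^\times$ is of permutation type. The group $S$ acts on $\Lambda_k$ by conjugation through $\sigma$.

**Notation 4.1.** Let $Q$ be a maximal subgroup of $S$, let $\rho$ be a lift of $\sigma$ on $Q$, and let $g\in S\setminus Q$. By Proposition 3.3 and 2.1, we have $\Lambda^Q/p\Lambda^Q=(\Lambda_k)^Q$. Call $x\in\Lambda^\times$ *admissible* for $(\rho,g)$ if
$$\bar x=\sigma(g)\quad\text{and}\quad x\rho(h)x^{-1}=\rho(ghg^{-1})\ \text{ for all }h\in Q .$$

Admissible elements exist. Indeed, let $x_0$ be any unit lifting $\sigma(g)$. Then $h\mapsto x_0\rho(g^{-1}hg)x_0^{-1}$ is a lift of $\sigma$ on $Q$. By Proposition 3.3, some $u\in1+q\Lambda$ conjugates it to $\rho$, and $ux_0$ is admissible. If $x$ is admissible, then the admissible elements are precisely the $(1+qa)x$ with $a\in\Lambda^Q$.

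For admissible $x$, the elements $x^p$ and $\rho(g^p)$ have the same reduction and act in the same way on $\rho(Q)$. So
$$x^p=(1+qr)\rho(g^p) \tag{4.1}$$
for a unique $r\in\Lambda^Q$. Since $x$ commutes with $\rho(g^p)$, it commutes with $r$. The image of $r$ in $\Lambda_k$ therefore lies in $(\Lambda_k)^S$. We denote this image by $r(x)$.

**Lemma 4.2.** *The class of $r(x)$ modulo $\mathrm{Tr}_Q^S((\Lambda_k)^Q)$ does not depend on $x$. It is zero if and only if $\rho$ extends to a lift of $\sigma$ on $S$.*

*Proof.* For $a\in\Lambda^Q$ we have
$$((1+qa)x)^p=(1+qa)(1+qxax^{-1})\cdots(1+qx^{p-1}ax^{1-p})\,x^p .$$
Thus $r((1+qa)x)=r(x)+\mathrm{Tr}_Q^S(a)$ in $\Lambda_k$. This proves the first statement.

If $\rho$ extends, then its value at $g$ is an admissible element with $r=0$.

Conversely, suppose that the class is zero. Then we can choose $x$ so that $r=pr'$ in (4.1). The element $r'$ commutes with $x$ and with $\rho(Q)$. By Lemma 2.2 there is $s\in1+q\,\mathcal O[r']$ with $s^p=1+qpr'$. Now $y=s^{-1}x$ is admissible and $y^p=\rho(g^p)$. So $\rho$ extends to $S$ by $g\mapsto y$. $\square$

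Let $1\ne t\in S$, and suppose that $\sigma$ has a lift on $\langle t^p\rangle$. Apply Notation 4.1 to $\langle t^p\rangle<\langle t\rangle$ with $g=t$, and put
$$\omega(t)=\mathrm{br}_{\langle t\rangle}(r(x))\in\Lambda_k(\langle t\rangle).$$

**Proposition 4.3.** *The element $\omega(t)$ depends only on $\sigma$ and $t$, and it is central in $\Lambda_k(\langle t\rangle)$. It is zero if and only if $\sigma$ has a lift on $\langle t\rangle$.*

*Proof.* Put $Q=\langle t^p\rangle$. Any two lifts on $Q$ are conjugate under $1+q\Lambda$, and such a conjugation does not change $r$ modulo $p$. Together with Lemma 4.2, this shows that $\omega(t)$ is well defined. It also shows that, if $\sigma$ has a lift on $\langle t\rangle$, then every lift on $Q$ extends to $\langle t\rangle$. The last statement now follows from Lemma 4.2 and (2.1).

Choose a $\langle t\rangle$-stable basis of $\bar\Lambda$. By Lemma 3.2, each $t$-fixed basis element has a preimage $y\in\Lambda^Q$. Write $xyx^{-1}=y+qz$ with $z\in\Lambda^Q$. Then
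$$x^pyx^{-p}=y+q\sum_{i=0}^{p-1}x^izx^{-i}.$$
By (4.1), the left side is congruent to $y+q(ry-yr)$ modulo $q^2$. So $ry-yr$ reduces modulo $p$ to a relative trace from $Q$. The images of the elements $y$ span $\Lambda_k(\langle t\rangle)$, so $\omega(t)$ is central. $\square$

The next proof is the main step. It uses the fact that the same element $r$ occurs in (4.1) for every element of the coset $Qg$.

**Proposition 4.4.** *Suppose that $\sigma$ has a lift on every cyclic subgroup $C$ of $S$ with $\Lambda_k(C)\ne0$. Then $\sigma$ has a lift on $S$.*

*Proof.* We may assume that $S\neq 1$ and, by induction, that there is a lift $\rho$ on a maximal subgroup $Q$. Choose $g$, $x$ and $r$ as in Notation 4.1, and choose an $S$-stable basis $\mathcal X$ of $\Lambda_k$.

Let $y\in\mathcal X$ have stabiliser not contained in $Q$. By Lemma 4.2 and (2.1), it suffices to show that $r(x)$ has coefficient $0$ at $y$.

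The stabiliser of $y$ maps onto $S/Q$, so it contains an element $t=hg$ with $h\in Q$. The unit $x_t=\rho(h)x$ is admissible for $(\rho,t)$, and hence for $(\rho|_{\langle t^p\rangle},t)$. Put
$$h'=h\,(ghg^{-1})\cdots(g^{p-1}hg^{1-p})\in Q,$$
so that $t^p=h'g^p$. As $r$ centralises $\rho(Q)$, we obtain
$$x_t^{\,p}=\rho(h')\,x^p=\rho(h')(1+qr)\rho(g^p)=(1+qr)\rho(t^p).$$
Therefore $\omega(t)=\mathrm{br}_{\langle t\rangle}(r(x))$.

Since $t$ fixes $y$, we have $\Lambda_k(\langle t\rangle)\ne0$. By hypothesis $\sigma$ has a lift on $\langle t\rangle$, so $\omega(t)=0$ by Proposition 4.3. Thus $r(x)$ has coefficient $0$ at every $t$-fixed element of $\mathcal X$, and in particular at $y$. $\square$

## 5. On modules with cyclic twisted diagonal vertices

Throughout this section $p$ is odd.

Let $D$ be a non-trivial cyclic $p$-group. For $1\le n\le|D|$, write $J_n$ for the indecomposable $kD$-module of dimension $n$. It is self-dual. It is induced from the maximal subgroup if $p\mid n$, and it has vertex $D$ otherwise. If $|D|=p$, then by [Gre62]
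$$J_m\otimes J_n\cong\bigoplus_{i=1}^{\min(m,\,n,\,p-m,\,p-n)}J_{|m-n|+2i-1}\ \oplus\ (\text{free}). \tag{5.1}$$

The following lemma is essentially Dade's description of the endopermutation modules of cyclic groups [Dad78]. We include a proof because we need it under a weaker hypothesis.

**Lemma 5.1.** *Let $D$ be a cyclic $p$-group and let $V$ be an indecomposable $kD$-module with vertex $D$. Suppose that every indecomposable summand of $\mathrm{End}_k(V)$ with vertex $D$ is trivial. Then $V$ lifts to an endopermutation $\mathcal OD$-module.*

*Proof.* Let $|D|=p^a$ and $n=\dim V$, so that $p\nmid n$. We use induction on $a$, the case $a=0$ being clear.

If $n\le p^{a-1}$, then $V$ is inflated from the quotient of order $p^{a-1}$. The hypotheses hold for that quotient, and we are done by induction.

The Heller operator and its inverse commute with reduction modulo $p$. They change the endomorphism module only by free summands. So, applying the previous case to $\Omega V$, we are also done if $n\ge p^a-p^{a-1}$.

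We show that $p^{a-1}<n<p^a-p^{a-1}$ is impossible. If $a=1$, then $p\ge5$, and $J_3$ is a summand of $\mathrm{End}_k(V)$ by (5.1). This contradicts the hypothesis.

Let $a\ge2$ and write $n=up^{a-1}+v$ with $0\le v<p^{a-1}$. Then $1\le u\le p-2$ and $p\nmid v$. Let $Z\le D$ have order $p$. The restriction of $V$ to $Z$ is the sum of $v$ copies of $J_{u+1}$ and $p^{a-1}-v$ copies of $J_u$. By (5.1), the multiplicity of $J_2$ in $\mathrm{Res}_Z\mathrm{End}_k(V)$ is $2v(p^{a-1}-v)$, which is prime to $p$.

On the other hand, every non-trivial summand of $\mathrm{End}_k(V)$ is induced from the maximal subgroup of $D$. Its restriction to $Z$ is therefore a sum of $p$ isomorphic modules. So the multiplicity is divisible by $p$, a contradiction. $\square$

**Proposition 5.2.** *Let $C$ be a cyclic $p$-group and let $N$ be an indecomposable $k(C\times H)$-module. Suppose that a vertex of $N$ meets $1\times H$ trivially, and that $\mathrm{End}_{kH}(N)$ is a permutation $kC$-module. Then $N$ lifts to an $\mathcal O(C\times H)$-lattice.*

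*Proof.* The vertex has the form $\{(u,\varphi(u))\mid u\in D\}$ for some $D\le C$ and some homomorphism $\varphi:D\to H$. Regard a source $V$ as a $kD$-module. Inducing $V$ from the vertex to $D\times H$ gives
$$W=V\otimes_kkH,\qquad (u,h)(v\otimes y)=uv\otimes\varphi(u)yh^{-1}.$$
Let $D$ act on the algebra $kH$ by conjugation through $\varphi$. Then $\mathrm{End}_{kH}(W)\cong\mathrm{End}_k(V)\otimes_kkH$ as $D$-algebras.

We first check the hypothesis of Lemma 5.1. We may assume that $D\ne1$. Let $D'$ be the maximal subgroup of $D$.

There is an indecomposable summand $N_1$ of $W$ such that $N$ is a summand of $\mathrm{Ind}_{D\times H}^{C\times H}(N_1)$. The module $N_1$ is not relatively $(D'\times H)$-projective, since $N$ is not. As $C$ is central in $C\times H$, the restriction of $N$ to $D\times H$ is a sum of copies of $N_1$. Hence $\mathrm{End}_{kH}(N_1)$ is a permutation $kD$-module.

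Choose a primitive idempotent $j\in(kH)^D$ such that $N_1$ is a summand of $W_j=V\otimes_kjkH$. The $kD$-module $jkHj$ is a permutation module, so
$$\mathrm{End}_{kH}(W_j)(D)\cong\mathrm{End}_k(V)(D)\otimes_k(jkHj)(D)$$
by [Lin18a, Proposition 5.9.2]. This algebra is non-zero, by Higman's criterion applied to $N_1$. Both factors are local, and the first has residue field $k$, so the product is local. It follows that $W_j=N_1\oplus N_2$ with $N_2$ relatively $(D'\times H)$-projective. Thus
$$\mathrm{End}_k(V)\otimes_kjkHj\cong\mathrm{End}_{kH}(N_1)\oplus(\text{a relatively $D'$-projective module}).$$
The module $jkHj$ has a trivial summand, because its Brauer quotient is non-zero. So every indecomposable summand of $\mathrm{End}_k(V)$ with vertex $D$ is a summand of the permutation module $\mathrm{End}_{kH}(N_1)$, and is trivial.

By Lemma 5.1, $V$ has an endopermutation lift $\hat V$. Put $\hat W=\hat V\otimes_{\mathcal O}\mathcal OH$ and $L=\mathrm{Ind}_{D\times H}^{C\times H}(\hat W)$. By Frobenius reciprocity, $\mathrm{End}_{\mathcal O(C\times H)}(L)$ is a sum of $|C:D|$ copies of $(\mathrm{End}_{\mathcal O}(\hat V)\otimes\mathcal OH)^D$, and likewise over $k$. By 2.1, every endomorphism of $L_k$ lifts to $L$. Hence idempotents lift, and so does the summand $N$ of $L_k$. $\square$

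## 6. Proof of Theorem 1.6

Let $S$ be a Sylow $p$-subgroup of $G$. For $m\ge1$, the kernel of $(\Lambda/p^{m+1}\Lambda)^\times\to(\Lambda/p^m\Lambda)^\times$ is isomorphic to the additive group $\Lambda_k$. We use the standard fact that, for $i>0$, restriction embeds $H^i(G,\Lambda_k)$ in $H^i(S,\Lambda_k)$ with image the stable classes [Bro82, III.10.3].

**6.1. Proof of Theorem 1.6 (i).** The condition is clearly necessary. Assume that it holds. Proposition 4.4 gives a lift $\rho_S$ on $S$.

For $q\mid p^m$, we construct compatible homomorphisms $\rho_m:G\to(\Lambda/p^m\Lambda)^\times$ that agree with $\rho_S$ on $S$, starting from $\sigma$. Their limit is the required lift.

Suppose that $\rho_m$ is given. The obstruction to lifting it modulo $p^{m+1}$ lies in $H^2(G,\Lambda_k)$ and vanishes on $S$. So there is a lift $\rho'$ of $\rho_m$ modulo $p^{m+1}$. Let $\xi\in H^1(S,\Lambda_k)$ be the class of the cocycle $u\mapsto\rho_S(u)\rho'(u)^{-1}$.

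We claim that $\xi$ is stable. Let $g\in G$, and choose $x\in\Lambda^\times$ reducing to $\rho'(g)$. Define a lift $\tau$ of $\sigma$ on $gSg^{-1}$ by
$$\tau(u)=x\rho_S(g^{-1}ug)x^{-1}.$$
The conjugate class ${}^g\xi$ is represented by $u\mapsto\tau(u)\rho'(u)^{-1}$. On $S\cap gSg^{-1}$, both $\tau$ and $\rho_S$ reduce to $\rho_m$. By Proposition 3.3 they are conjugate there under $1+p^m\Lambda$. So $\xi$ and ${}^g\xi$ have the same restriction to this subgroup, as claimed.

Thus $\xi$ is the restriction of a class on $G$. After adding a coboundary, we obtain a cocycle on $G$ that extends $u\mapsto\rho_S(u)\rho'(u)^{-1}$. Multiplying $\rho'$ by this cocycle gives $\rho_{m+1}$. $\square$

**6.2. Proof of Theorem 1.6 (ii).** Suppose that two lifts on $G$ are congruent modulo $p^m$, where $q\mid p^m$. Modulo $p^{m+1}$ they differ by a class in $H^1(G,\Lambda_k)$. This class vanishes on $S$ by Proposition 3.3, so it is zero. Hence conjugation by an element of $1+p^m\Lambda$ makes the lifts congruent modulo $p^{m+1}$. Passing to the limit proves the first assertion. The second is contained in Proposition 3.3. $\square$

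**Corollary 6.3.** *Let $L$ and $L'$ be lattices for a finite group, with $\bar L\cong\bar L'$. If $L$ is a $p$-permutation module, then $L\cong L'$.*

*Proof.* Identify $L$ and $L'$ as $\mathcal O$-modules by lifting the given isomorphism, and apply Theorem 1.6 (ii) to $\mathrm{End}_{\mathcal O}(L)$. $\square$

**6.4. Proof of Corollary 1.7.** Take $\Lambda=M_n(\mathcal O)$ with $n=\dim V$. Let $C$ be a cyclic $p$-subgroup of $G$. Each indecomposable summand of $\mathrm{Res}_C(V)$ has the form $\mathrm{Ind}_D^C(U)$, where $U$ is an indecomposable summand of $\mathrm{Res}_D(V)$ with vertex $D$. Then $\mathrm{End}_k(U)$ is a permutation $kD$-module, so $U$ lifts by Lemma 5.1. Hence $\mathrm{Res}_C(V)$ lifts, and Theorem 1.6 applies. $\square$

## 7. Proofs of Theorems 1.3 and 1.4

**Notation 7.1.** Let $X$ be an equivalence over $\bar{\mathcal O}$. Since block algebras are symmetric, type (M) is the case $U=U'=0$ of type (S), and we treat it as such.

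Choose a bounded complex $T$ of projective right $B$-modules with an isomorphism $\bar T\cong X$ over $\bar B$. In type (S) we take $T$ to be a projective module. In type (D) we take a tilting complex, using 2.3 (a), 2.3 (c) and Lemma 2.4 (ii).

Put $\Lambda=\mathrm{End}(T)$. By Lemma 2.4 (i), the left action of $G$ on $X$ defines a homomorphism $\sigma:G\to\bar\Lambda^\times$. As an $(\bar A,\bar A)$-bimodule,
$$\bar\Lambda\cong\bar A\ \text{ in type (D)},\qquad \bar\Lambda\cong X\otimes_{\bar B}X^*\cong\bar A\oplus U\ \text{ in type (S)}.$$
Under conjugation, $A$ is a summand of the permutation module $\mathcal OG$, and $U$ is projective. So $\sigma$ is of permutation type.

For a non-trivial $p$-subgroup $C$, we have $\Lambda_k(C)\cong kC_G(C)\mathrm{br}_C(b)$. This is zero unless $C$ is conjugate to a subgroup of $P$. The existence of a lift of $\sigma$ on $C$ is invariant under conjugation in $G$. By Theorem 1.6, therefore, $\sigma$ has a lift on $G$ as soon as the following holds:

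> $(\ast)$ $\sigma$ has a lift on every cyclic subgroup of $P$.

**7.2. Proof of Theorem 1.3.** Clearly (i) implies (ii) and (iii). We show that each of (ii) and (iii) implies $(\ast)$, and that $(\ast)$ implies (i).

Assume (ii), and let $Y$ be a lift of $\mathrm{Res}_{C\times H}(X)$ for a cyclic subgroup $C$ of $P$. Replacing $Y$ by $Yc$, we may assume that its terms are right $B$-modules. By Lemma 2.4 (ii), the isomorphism $\bar T\cong X\cong\bar Y$ lifts to $T\cong Y$. The action of $C$ on $Y$ then gives a lift of $\sigma$ on $C$.

Assume (iii). In the same way, $\sigma$ lifts to a homomorphism $G\to(\Lambda/qp^e\Lambda)^\times$. Let $t\in P$ have order $p^n$, so that $n\le e$, and choose $x\in\Lambda^\times$ reducing to the image of $t$. Then $x^{p^n}=1+qp^nr$ for some $r$ that commutes with $x$. Let $s$ be the $p^n$-th root given by Lemma 2.2. Then $t\mapsto s^{-1}x$ is a lift of $\sigma$ on $\langle t\rangle$.

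Now assume $(\ast)$. Then $\sigma$ has a lift on $G$, which extends to an algebra homomorphism $\rho:\mathcal OG\to\Lambda$. The idempotent $\rho(b)$ is congruent to $1$ modulo $q$, so it equals $1$. Thus $\rho$ factors through $A$.

*Type* (S). The map $\rho$ makes $T$ into an $(A,B)$-bimodule $\hat X$ with reduction $X$. It is projective on the left, because it is $\mathcal O$-free and $\hat X_k$ is projective. Let $\hat U$ be a projective bimodule lifting $U$. The $\mathcal O(G\times G)$-lattices $\hat X\otimes_B\hat X^*$ and $A\oplus\hat U$ have isomorphic reductions, and the second is a $p$-permutation module. By Corollary 6.3 they are isomorphic. The same argument applies to $\hat X^*\otimes_A\hat X$. So $\hat X$ is an equivalence of the same type as $X$.

Every lift of $X$ is isomorphic to $T$ as a right module and arises from a lift of $\sigma$. Uniqueness therefore follows from Theorem 1.6 (ii).

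*Type* (D). The map $\rho:A\to\Lambda$ is an isomorphism modulo $q$, hence an isomorphism. By 2.3 (b), the pair $(T,\rho)$ comes from an equivalence $\hat X$ over $\mathcal O$. Let $X'$ be its reduction.

By construction, there is an isomorphism $X'\cong X$ in the homotopy category of right $\bar B$-modules that commutes with the action of each element of $\bar A$. So $\mathrm{RHom}_{\bar B}(X',X)$ has homology only in degree $0$, where it is the bimodule $\bar A$. Evaluation gives isomorphisms
$$X\cong\mathrm{RHom}_{\bar B}(X',X)\otimes^{\mathbf L}_{\bar A}X'\cong X'$$
in the derived category of bimodules. Thus $\hat X$ lifts $X$.

Let $\hat X_1$ be another lift. By Lemma 2.4, $\mathrm{RHom}_B(\hat X,\hat X_1)$ is an $\mathcal O$-free bimodule in degree $0$ with reduction $\bar A$. By Corollary 6.3 it is isomorphic to $A$. Evaluation then gives $\hat X_1\cong\hat X$. $\square$

**7.3. Proof of Theorem 1.4.** Let $C\le P$ be cyclic, and let $N$ be an indecomposable summand of $\mathrm{Res}_{C\times H}(M)$. The $kC$-module $\mathrm{End}_{kH}(N)$ is a summand of $\mathrm{End}_{kH}(M)$, which is a permutation module by Notation 7.1. So $N$ lifts, by Proposition 5.2. Hence $M$ lifts on $C$, and Theorem 1.3 applies. $\square$

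**7.4. Proof of Corollary 1.5.** (i) Take $\Lambda=B$ and $\sigma(g)=\alpha(gb)$. This is the situation of Notation 7.1 for the bimodule ${}_\alpha B_k$.

Let $u\in P$ have order $p^n$. Write $\sigma(u)=w\,hc\,w^{-1}$ with $w\in B_k^\times$ and $h\in H$. As $\sigma(u)$ has $p$-power order, we may replace $h$ by its $p$-part. The element $h^{p^n}$ acts trivially on the non-zero free $k\langle h\rangle$-module $B_k$, so $h^{p^n}=1$.

If $\hat w\in B^\times$ lifts $w$, then $u\mapsto\hat w\,hc\,\hat w^{-1}$ is a lift of $\sigma$ on $\langle u\rangle$. So $(\ast)$ holds, and $\alpha$ lifts to a homomorphism $\hat\alpha:A\to B$. It is an isomorphism, because its reduction is one.

(ii) We use the theorem of Roggenkamp and Scott [RS87]: if $H$ is a finite $p$-group, then every group of units of augmentation $1$ in $\mathcal OH$ of order $|H|$ is conjugate to $H$.

Since $p$ is odd, $\mathcal O$ has no non-trivial root of unity of $p$-power order. So $\hat\alpha(G)$ consists of units of augmentation $1$, and it is conjugate to $H$. Now reduce modulo $p$. $\square$

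## 8. Proof of Proposition 1.8

(i) Let $p=2$. Let $\Lambda$ be the twisted group algebra of $G=C_4\times C_4$ generated by $x$ and $y$ with
$$x^4=y^4=1,\qquad yx=-xy .$$
Then $\Lambda_k=kG$. The natural map $G\to\Lambda_k^\times$ acts trivially by conjugation, so it permutes a basis.

Every element $x^iy^j$ has fourth power $1$, and it has square $1$ when $i$ and $j$ are even. So the map has a lift on every cyclic subgroup. A lift on $G$ would give a surjection $\mathcal OG\to\Lambda$, by Nakayama's lemma. This is impossible, because $\Lambda$ is not commutative.

(ii) Let $G=H=P=\langle g\rangle$ have order $p^e$. Put $z=g^{p^{e-1}}$ and $w=z-1$. Choose $\lambda\in\mathcal O$ whose image in $k$ is not in $\mathbb F_p$.

From $(1+w)^p=1$ we get $w^p\in pw\,\mathcal OP$. Hence $w^j\in p^{\lfloor(j-1)/(p-1)\rfloor}\mathcal OP$ for $j\ge1$. For $1\le j\le p^e$ we have
$$v_p\binom{p^e}{j}=e-v_p(j)\qquad\text{and}\qquad v_p(j)\le\Big\lfloor\frac{j-1}{p-1}\Big\rfloor .$$
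So $(1+\lambda w)^{p^e}\equiv1\pmod{p^e}$, and $g\mapsto g(1+\lambda w)$ defines an endomorphism of $(\mathcal O/p^e\mathcal O)P$. It acts on $J(kP)/J(kP)^2$ as multiplication by $1$ if $e\ge2$, and by $1+\lambda$ if $e=1$. Hence it is an automorphism, and it gives a Morita self-equivalence.

Suppose that the reduction of this equivalence modulo $p$ lifts. Then the corresponding automorphism of $kP$ lifts to $\mathcal OP$. As in 7.4, the lift maps $P$ to a conjugate of $P$, which is $P$ itself because $\mathcal OP$ is commutative. But the image of $g$ in $kP$ is $(1-\lambda)g+\lambda gz$, which is not an element of $P$. This is a contradiction. $\square$
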